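# Strichartz and resolvent estimates for planar magnetic fields of finite flux

Claude

*Autonomous unpublished manuscript*

**Abstract.** We consider the magnetic Laplacian in the plane for an arbitrary field $B$ that is integrable or, more generally, a finite measure. We prove global-in-time Strichartz estimates and uniform resolvent estimates, with constants that depend on $B$ only through its total variation. In particular, the spectrum is purely absolutely continuous. No smallness, smoothness, decay rate, symmetry or spectral condition is assumed. The proof uses the lineal gauge from the dimensional reduction of anyons, which turns the problem into one-dimensional evolution equations with integrable coefficients.

## 1. Introduction

### 1.1. Motivation

Two scale-invariant families of inequalities describe the dispersion of a free quantum particle: the Strichartz estimates and the uniform resolvent estimates of Kenig, Ruiz and Sogge [KRS]. It is natural to ask which magnetic fields preserve them. In dimension three and higher there is a well-developed theory for short-range vector potentials (see e.g. [DFVV, EGS]). In the plane, by Stokes' theorem, a field with nonzero flux has no short-range potential.

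The planar results closest to ours concern potentials homogeneous of degree $-1$, that is, a single Aharonov–Bohm solenoid up to gauge. Explicit kernels then give pointwise decay, Strichartz estimates and uniform resolvent estimates [FFFP, GYZZ, FZZ]. For regular decaying fields, time decay is known in weighted $L^2$ spaces [Kov]. For several solenoids, high-energy resolvent bounds and local smoothing are known [YaM]. Positive eigenvalues have been excluded when $|\mathbf x|B$ vanishes at infinity in a suitable sense [AHK]. To our knowledge, for general $B\in L^1(\mathbb R^2)$ neither family of estimates was known, nor was the absence of eigenvalues.

Our starting point comes from another subject. Q. Yang [YaQ] derived a one-dimensional model for confined anyons by passing from the Coulomb gauge to a *lineal gauge*, in which the potential has a single component. We use the same change of gauge, with no confinement, to settle these questions for every field of finite total variation.

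### 1.2. Model

Write $\mathbf x=(x,y)$ and $\mathbf x^\perp=(-y,x)$. Let $B$ be a finite signed Borel measure on $\mathbb R^2$, with total variation $\|B\|$. Set
$$\mathbf A=\frac{\mathbf x^\perp}{2\pi|\mathbf x|^2}*B,\qquad \mathbf D_{\mathbf A}=-i\nabla+\mathbf A .$$
The magnetic Laplacian $H_B$ is the self-adjoint operator associated with the form $\|\mathbf D_{\mathbf A}u\|_2^2$ on
$$\mathcal Q_B=\{u\in L^2:\ \mathbf Au\in L^1_{\rm loc},\ \mathbf D_{\mathbf A}u\in L^2\}.$$
This form is closed and densely defined (Appendix C). It gives the usual operator for regular fields, and the Friedrichs extension for finitely many solenoids. The scaling $B\mapsto\lambda^2B(\lambda\,\cdot)$ preserves $\|B\|$.

For smooth $B$, the lineal gauge of [YaQ] is the potential $(T[B],0)$, where
$$T[B](x,y)=-\frac12\int_{\mathbb R}\operatorname{sgn}(y-y')B(x,y')\,dy'. \tag{1.1}$$
It satisfies
$$\int_{\mathbb R}\|T[B](x,\cdot)\|_\infty\,dx\le\tfrac12\|B\|. \tag{1.2}$$
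Thus a wave travelling in the $x$ direction, with $x$ regarded as time, sees a potential that is integrable in time.

### 1.3. Results

**Theorem 1.1 (Resolvent).** *Let $M>0$ and $6\le q<\infty$. There is $C=C(M,q)$ such that, whenever $\|B\|\le M$,*
$$\|(H_B-z)^{-1}f\|_{q}\le C|z|^{-2/q}\|f\|_{q'}\qquad\text{for } z\in\mathbb C\setminus[0,\infty),\ f\in L^2\cap L^{q'}.$$

**Corollary 1.2 (Spectrum).** *For every finite measure $B$, the spectrum of $H_B$ is purely absolutely continuous.*

**Theorem 1.3 (Dynamics).** *Let $M>0$, $2\le q<\infty$ and $1/p+1/q=1/2$. There is $C=C(M,q)$ such that, whenever $\|B\|\le M$,*
$$\|e^{-itH_B}u_0\|_{L^p(\mathbb R;L^q(\mathbb R^2))}\le C\|u_0\|_2 .$$

The ranges of $q$ are those of the free Laplacian. The theorems cover any summable family of solenoids, uniformly in their positions.

The dependence on $\|B\|$ cannot be removed. Indeed, constant fields cut off to large discs approximate the Landau Hamiltonian, which has eigenvalues. By scaling, no other Lebesgue norm of $B$ controls the constants. Our constants come from a compactness argument and are not explicit. We do not prove $L^1\to L^\infty$ decay.

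Besides (1.1), we draw on the following known ideas.

- A space variable is treated as time in [KTZ, BIKT].
- The factor $w$ in Lemma 2.2 extends the factor $|\mathbf x|^{|\alpha|}$ used in anyon trial states [AGL], and the mollifier there is a magnetic quantization in the sense of [MP].
- The scheme of Section 2.4, which proves rapid decay and then applies unique continuation, follows [IJ, KoT]. The mode-by-mode radial estimate is modelled on [IJ].
- The combination of linear weights with an inversion is classical (see e.g. [Wol]).

Section 2 proves Theorem 1.1 and Corollary 1.2, and Section 3 proves Theorem 1.3. Both sections treat $B\in C_c^\infty$, which suffices by Appendix C. Appendices A and B contain one-dimensional lemmas, and Appendix D states the standard estimates that we use.

## 2. Estimates for stationary solutions

From now on $B\in C_c^\infty$, $\|B\|\le M$, and $H=\mathbf D_{\mathbf A}^2$ for any smooth potential $\mathbf A$ of $B$. Implicit constants depend only on $M$ and on Lebesgue exponents, unless indicated. We write $\mathbb D(\mathbf x,r)$ for discs, $D_x=-i\partial_x$, $D_y=-i\partial_y$, and
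$$g^\sharp(\mathbf x)=\|g\|_{L^2(\mathbb D(\mathbf x,3))},\qquad m(\mathbf x)=\int_{\mathbb D(\mathbf x,3)}|B| .$$
Note that $\|g^\sharp\|_t\lesssim\|g^\sharp\|_s$ for $s\le t$, and that
$$\|m\|_1+\|m\|_\infty+\|m\|_{L^1_xL^2_y}\lesssim\|B\|. \tag{2.1}$$

Let $u\in\mathcal D(H)$, $E\in[0.9,1.1]$ and $\varepsilon\in(0,1]$. Given a splitting $(H-E)u=f=f_1+f_2$ in $L^2$, put
$$\mathcal N=\|f_1^\sharp\|_{6/5}+\varepsilon^{-1/2}\|f_2\|_2+\varepsilon^{1/2}\|u\|_2,\qquad S=\|u\|_\infty. \tag{2.2}$$
By (D.2), $S$ is finite. Also $\|f^\sharp\|_s\lesssim\mathcal N$ for $s\ge2$. The main estimate of this section is the following.

**Proposition 2.1 (Stationary estimate).** $\|u\|_6+\|u\|_\infty\lesssim\mathcal N$.

It follows from Lemma 2.4 in Section 2.2 and Lemma 2.7 in Section 2.4.

### 2.1. Smoothing the field

Fix a radial function $0\le\rho\in C_c^\infty(\mathbb D(0,1))$ with integral one, and let $\rho_h=h^{-2}\rho(\cdot/h)$. The field $\tilde B=\rho*B$ and each of its derivatives are $O(m)$.

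**Lemma 2.2 (Smoothing).** *Let $0<\delta<1$. There are a smooth potential $\tilde{\mathbf A}$ of $\tilde B$ and a linear map $u\mapsto U$, with $U(\mathbf x)$ depending only on $u|_{\mathbb D(\mathbf x,1)}$, such that the following holds. Let $\tilde H=\mathbf D_{\tilde{\mathbf A}}^2$, $u\in H^2_{\rm loc}$, $0\le E\le2$ and $f=(H-E)u$. Then*
$$U\text{ and each of its }\tilde{\mathbf A}\text{-covariant derivatives are }O_\delta(u^\sharp), \tag{2.3}$$
$$|(\tilde H-E)U|\lesssim_\delta f^\sharp+m\,u^\sharp, \tag{2.4}$$
$$\|u-U\|_{L^1(\mathbb D(\mathbf x,1))}\le C\delta\,(u^\sharp+f^\sharp)(\mathbf x), \tag{2.5}$$
$$|u|\le C\,(U^\sharp+f^\sharp+\delta u^\sharp), \tag{2.6}$$
*where $C$ does not depend on $\delta$.*

*Proof.* Let $\Gamma=\frac1{2\pi}(\rho*\log|\cdot|-\log|\cdot|)$. This function is nonnegative, radially nonincreasing and supported in the unit disc. It satisfies $\Gamma,\nabla\Gamma\in L^1$ and $-\Delta\Gamma=\delta_0-\rho$. With $B_\pm$ the positive and negative parts of $B$, set
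$$\Phi_\pm=\Gamma*B_\pm,\qquad \mathbf a=-\nabla^\perp(\Phi_+-\Phi_-),\qquad \tilde{\mathbf A}=\mathbf A-\mathbf a,\qquad w=e^{-\Phi_+-\Phi_-}.$$
Then $\operatorname{div}\mathbf a=0$, $\operatorname{curl}\tilde{\mathbf A}=\tilde B$, $w\in C^2$ and $0<w\le1$. Define
$$U(\mathbf x)=\int\rho_\delta(\mathbf z-\mathbf x)\exp\Big(i\int_{[\mathbf x,\mathbf z]}\tilde{\mathbf A}\Big)u(\mathbf z)\,d\mathbf z .$$

This formula is gauge covariant. Fix $\mathbf x_0$ and write $m=m(\mathbf x_0)$ and $\mathbb D_r=\mathbb D(\mathbf x_0,r)$. We may put $\tilde{\mathbf A}$ in the Poincaré gauge centred at $\mathbf x_0$. Then $\tilde{\mathbf A}$ and its derivatives are $O(m)$ on $\mathbb D_2$. This gives (2.3) and, with $v=\rho_\delta(\cdot-\mathbf x_0)$,
$$(\tilde H-E)U(\mathbf x_0)=\int u\,(-\Delta-E)v+O_\delta(m\,u^\sharp(\mathbf x_0)).$$

The functions $\Phi_\pm,\nabla\Phi_\pm,\Delta\Phi_\pm$ are $O(m)$ in $L^1(\mathbb D_2)$. For a cutoff $\zeta\ge0$ supported in $\mathbb D_2$ and equal to $1$ on $\mathbb D_1$,
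$$\int\zeta|\nabla\Phi_\pm|^2e^{-\Phi_\pm}=\int\Delta\zeta\,(e^{-\Phi_\pm}-1)+\int\zeta e^{-\Phi_\pm}\Delta\Phi_\pm\lesssim m .$$
Hence $1-w$, $\nabla w$, $\Delta w$, $\mathbf a$, $|\mathbf a|^2w$ and $|\mathbf a||\nabla w|$ are all $O(m)$ in $L^1(\mathbb D_1)$. Expanding $H$, we obtain
$$\|(H-E)(wv)-(-\Delta-E)v\|_1\lesssim_\delta m .$$
Now $\int u\,\overline{(H-E)(wv)}=\int fwv$, and $\sup_{\mathbb D_2}|u|\lesssim(u^\sharp+f^\sharp)(\mathbf x_0)$ by (D.2). This proves (2.4).

Integrating the covariant derivative along segments gives
$$\|u-U\|_{L^1(\mathbb D_1)}\le\delta\|\mathbf D_{\tilde{\mathbf A}}u\|_{L^1(\mathbb D_2)}\le\delta\|\mathbf D_{\mathbf A}u\|_{L^1(\mathbb D_2)}+\delta\|\mathbf a\|_{L^1(\mathbb D_2)}\sup_{\mathbb D_2}|u| .$$
By (D.2), this implies (2.5) and then (2.6). ∎

We will apply (2.6) in monotone seminorms satisfying $\|g^\sharp\|\le C'\|g\|$ with an absolute constant $C'$. Examples are the $L^q$ norms with $q\ge2$, and $\|e^\varphi\cdot\|_\infty$ with $\varphi$ 1-Lipschitz. We fix $\delta$ small enough to absorb the last term of (2.6), so that
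$$\|u\|\lesssim\|U\|+\|f^\sharp\|\qquad\text{whenever }\|u\|<\infty. \tag{2.7}$$

### 2.2. Reduction to one dimension

We return to the setting of (2.2). Let $\Pi_1,\Pi_2$ be the components of $\mathbf D_{\tilde{\mathbf A}}$. In a gauge where the $j$-th component of the potential vanishes, $g(\Pi_j)$ is convolution with $\check g$ in the $j$-th variable. So in any gauge $|g(\Pi_j)V|$ is at most the convolution of $|\check g|$ and $|V|$ in that variable.

Let $\chi$ be smooth, even, equal to $1$ on $[-0.8,0.8]$ and supported in $[-0.9,0.9]$. We decompose
$$U=\chi(\Pi_2)U+(1-\chi(\Pi_2))\chi(\Pi_1)U+W,\qquad W=(1-\chi(\Pi_2))(1-\chi(\Pi_1))U. \tag{2.8}$$
We study $\chi(\Pi_2)U$ in the lineal gauge $\tilde{\mathbf A}=(T,0)$, where $T=T[\tilde B]$. Each estimate on its modulus also holds for $\chi(\Pi_1)U$, with $x$ and $y$ exchanged.

Choose a smooth even function $k=k_E$ equal to $\sqrt{E-\eta^2}$ for $|\eta|\le0.92$, with $k''\le-1/2$ everywhere and $k''=-1$ for $|\eta|\ge0.94$. Define the right- and left-moving waves
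$$v_\pm=\chi(D_y)\Pi_1U\pm(k\chi)(D_y)U,\qquad\text{so that}\qquad \chi(\Pi_2)U=\frac{1}{2k}(D_y)(v_+-v_-). \tag{2.9}$$
Here $1/2k$ is understood to be cut off smoothly just outside $[-0.9,0.9]$.

**Lemma 2.3 (One-dimensional equations).** *There is a finite positive measure $\omega$ on $\mathbb R^2$, independent of $B$, $u$ and $E$, such that*
$$(D_x+T\mp k(D_y))v_\pm=G_\pm,\qquad |G_\pm|+|W|\le\omega*(f^\sharp+Sm). \tag{2.10}$$

*Proof.* The commutator $[T,g(D_y)]$ has kernel $(T(x,y)-T(x,y'))\check g(y-y')$, and $\partial_yT=-\tilde B$. Therefore
$$|[T,g(D_y)]V|\lesssim\|V\|_\infty\,\omega_g*m,$$
where $\omega_g$ is a positive measure on the $y$ axis of mass $\int|s\check g(s)|\,ds$. The same bound holds for $[\partial_xT,g(D_y)]$. It also holds for $[T,[T,g(D_y)]]$, since $\|T\|_\infty\lesssim1$. By (2.3) it follows that
$$|[\tilde H,g(\Pi_2)]U|\lesssim S\,\omega_g*m,$$
and likewise for $\Pi_1$.

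Let $F=(\tilde H-E)U$. Since $\Pi_1^2U=F+(E-D_y^2)U$, the equation in (2.10) holds with
$$G_\pm=\chi(D_y)F+[T,\chi(D_y)]\Pi_1U\pm[T,(k\chi)(D_y)]U .$$
The bound on $G_\pm$ follows from (2.3) and (2.4).

For $W$, let $g_s(\eta)=e^{-s(\eta^2-E/2)}(1-\chi(\eta))$. On its support $\eta^2-E/2\ge0.09$. The mass and first moment of $|\check g_s|$ are therefore $O(e^{-cs})$, and $|\check g_s|$ is largest for $E=1.1$. Differentiating $g_s(\Pi_2)g_s(\Pi_1)U$ in $s$ gives
$$W=\int_0^\infty g_s(\Pi_2)\Big(g_s(\Pi_1)F+[\tilde H,g_s(\Pi_1)]U\Big)\,ds,$$
which has the required bound. ∎

Define $\|g\|_*=\sup_{\mathbf z,\,R\ge1}R^{-1/2}\|g\|_{L^2(\mathbb D(\mathbf z,R))}$.

**Lemma 2.4 (Reduction to a pointwise bound).**
$$\|v_\pm\|_{L^\infty_xL^2_y}+\|W\|_2+\|u\|_6+\|u\|_*\lesssim\mathcal N+S .$$

*Proof.* Suppose $(D_x+T\mp k(D_y))v=G_1+G_2$ on $I\times\mathbb R$, and let $x_0\in I$. By (1.2), the interval $I$ splits into boundedly many pieces on which $T$ is small in $L^1_xL^\infty_y$. Hence (D.3) gives
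$$\|v\|_{L^6(I\times\mathbb R)}+\|v\|_{L^\infty_x(I;L^2_y)}\lesssim\|v(x_0)\|_2+\|G_1\|_{L^{6/5}(I\times\mathbb R)}+\|G_2\|_{L^1_x(I;L^2_y)}. \tag{2.11}$$

Partition $\mathbb R$ into intervals $I$ of length $1/\varepsilon$, and choose $x_0$ in each by averaging. For $v=v_\pm$, the left side of (2.11) is bounded by a constant times
$$\varepsilon^{1/2}\|v_\pm\|_{L^2}+\varepsilon^{-1/2}\|\omega*f_2^\sharp\|_{L^2}+\|\omega*f_1^\sharp\|_{L^{6/5}}+S\|\omega*m\|_{L^1_xL^2_y},$$
with all norms taken on $I\times\mathbb R$. As sequences indexed by $I$, these four terms are $O(\mathcal N+S)$ in $\ell^2$, $\ell^2$, $\ell^{6/5}$ and $\ell^1$ respectively. So $v_\pm$ is $O(\mathcal N+S)$ in $L^6\cap L^\infty_xL^2_y$.

By (2.10), $W$ is $O(\mathcal N+S)$ in $L^2\cap L^6$. Then (2.8) and (2.9) bound $\|U\|_6+\|U\|_*$, and (2.7) finishes the proof. ∎

### 2.3. Weighted estimates

We next prove two Carleman estimates. The first uses the lineal gauge, and the second uses its polar analogue. In both, $u\in H^2$ has compact support.

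**Lemma 2.5 (Linear weights).** *There is $c_0>0$ with the following property. Suppose that $u$ is supported in a compact convex set, and that $\int|B|\le c_0$ on some neighbourhood of this set. Then for $\tau\ge1$ and $0\le E\le1$,*
$$\|e^{\tau x}u\|_\infty\lesssim\tau^{-1/2}\|(1+|x|)e^{\tau x}(H-E)u\|_2 .$$

*Proof.* Cutting off $B$ and changing gauge on a convex neighbourhood of the support, we may assume $\|B\|\le c_0$. After rescaling by $\tau$, we must prove, for $0\le E\le1$ and $f=(H-E)u$, that
$$N:=\|e^xu\|_\infty\lesssim J:=\tau^{1/2}\|(1+|x|/\tau)e^xf\|_2 .$$

In the lineal gauge let $P=U$, $Q=(\partial_x+iT)U$ and $F=(\tilde H-E)U$. Then
$$\partial_xP=Q-iTP,\qquad\partial_xQ=(D_y^2-E)P-iTQ-F .$$
Take the Fourier transform in $y$, and regard the terms containing $T$ or $F$ as sources $g_1,g_2$. Let $\lambda=\eta^2-E$ and $\kappa=1+|\eta|$. For each $\eta$ we claim that
$$\sup_x e^x(\kappa^{1/2}|\hat P|+\kappa^{-1/2}|\hat Q|)\lesssim\int e^x(\kappa^{1/2}|\hat g_1|+\kappa^{-1/2}|\hat g_2|)\,dx .$$
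If $\lambda\le1/4$, the fundamental matrix is $O(e^{|x|})$, and we integrate from $+\infty$. If $\lambda>1/4$, the functions $e^x(\lambda^{1/4}\hat P\pm\lambda^{-1/4}\hat Q)$ solve scalar equations with the constant real rates $1\pm\sqrt\lambda$. They have compact support, so we can integrate each in its direction of non-growth. This proves the claim.

Let $X=\sup_xe^x(\|P\|_{H^{1/2}_y}+\|Q\|_{H^{-1/2}_y})$, which is finite. Multiplication by $T(x,\cdot)$ on $H^{\pm1/2}_y$ has norm $O(\|T(x,\cdot)\|_{W^{1,\infty}})$, and the integral of this norm in $x$ is $O(c_0)$. Minkowski's inequality, (2.1) and (2.4) give
$$X\lesssim c_0(X+N)+J. \tag{2.12}$$

Split $U$ smoothly at frequency $\Lambda\ge1$ in $y$. Use Cauchy–Schwarz for the low frequencies, and the bound (2.3) on $\partial_yU$ for the high frequencies. With (2.7), this gives
$$N\lesssim\|e^xU\|_\infty+J\lesssim\Lambda^{1/2}X+\Lambda^{-1}N+J. \tag{2.13}$$
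Choose $\Lambda$ large and then $c_0$ small. ∎

For $K\ge8$ and $R\ge2$, define the bounded, nondecreasing, $K$-Lipschitz weight
$$\varphi(r)=\int_R^{\max(r,R)}\Big(\frac{K^2R^2}{s^2}-1\Big)_+^{1/2}ds,\qquad r=|\mathbf x|. \tag{2.14}$$

**Lemma 2.6 (Radial weights).** *For $K\ge8$ there are $c_K,R_K>0$, depending only on $K$ and $M$, with the following property. Suppose that $R\ge R_K$, that $u$ is supported in $\{2R\le r\le R'\}$, and that $\int_{R\le r\le2R'}|B|\le c_K$. Then*
$$\|e^\varphi u\|_\infty\lesssim_K J:=\sum_{j\ge0}2^{j/2}\|e^\varphi(H-1)u\|_{L^2(2^j\le r<2^{j+1})} .$$

*Proof.* Apply Lemma 2.2 at length scale $1/K$, on which $\varphi$ varies by $O(1)$. In this proof $U$, $\tilde B$, $m$ and $\sharp$ refer to that scale, and constants may depend on $K$. Put $f=(H-1)u$, $N=\|e^\varphi u\|_\infty$ and $b(r)=\int_{||\mathbf x|-r|\le1}|B|$.

Away from the origin use the gauge $a(r,\theta)\,dr+\alpha(r)\,d\theta$, where
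$$\alpha(r)=\frac1{2\pi}\int_{|\mathbf x|<r}\tilde B,\qquad\partial_\theta a=\alpha'-r\tilde B,\qquad\int a\,d\theta=0 .$$
It has the correct curl and the correct circulation around the origin. We have $|\alpha|\le M$ and $\sup_\theta m+\int m\,r\,d\theta\lesssim b(r)$. It follows that $\|\partial_\theta^ja\|_{L^1(d\theta)}\lesssim r^{j-1}b(r)$ for $j=1,2$.

Let $P=r^{1/2}U$, $Q=(\partial_r+ia)P$ and $F=(\tilde H-1)U$. Their angular Fourier coefficients satisfy
$$P_\ell'=Q_\ell-i(aP)_\ell,\qquad Q_\ell'=\Big(\frac{(\ell+\alpha)^2-1/4}{r^2}-1\Big)P_\ell-i(aQ)_\ell-r^{1/2}F_\ell .$$
With $\kappa=\kappa_\ell(r)$ as in Appendix B, put
$$X=\sup_re^\varphi\big(\|\kappa^{1/2}P_\ell\|_{\ell^2}+\|\kappa^{-1/2}Q_\ell\|_{\ell^2}\big).$$
Apply Lemma B.1 to each mode and take the $\ell^2$ norm. By (2.4), $F=F^{(1)}+F^{(2)}$ with $|F^{(1)}|\lesssim mu^\sharp$ and $|F^{(2)}|\lesssim f^\sharp$. We estimate the sources in turn.

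- By Minkowski's inequality and Lemma B.2, the terms containing $a$ contribute $O(c_KX)$.
- By (B.2),
$$\|\kappa^{-1/2}r^{1/2}F^{(1)}_\ell\|_{\ell^2}\lesssim r^{1/2}\|F^{(1)}\|_{L^2(d\theta)}+r\|F^{(1)}\|_{L^1(d\theta)}\lesssim b(r)e^{-\varphi}N .$$
So $F^{(1)}$ contributes $O(c_KN)$.
- By (B.2) and Cauchy–Schwarz on each dyadic interval in $r$, the term $F^{(2)}$ contributes $O(J)$.

Thus (2.12) holds with $c_K$ in place of $c_0$. Now split $U$ smoothly at angular frequency $\Lambda r$. We have $\sum_{|\ell|\le\Lambda r}\kappa^{-1}\lesssim\Lambda r$ and $r^{-1}|\partial_\theta U|\lesssim u^\sharp$. This gives (2.13) with the weight $e^\varphi$, and we conclude as before. ∎

### 2.4. The pointwise bound

**Lemma 2.7 (Pointwise bound).** *In the setting of (2.2), $S\lesssim\mathcal N$.*

*Proof.* By scaling we may take $E=1$. If the lemma fails, there are $B_n,u_n,\varepsilon_n$ and splittings of $f_n=(H_n-1)u_n$ such that
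$$\|B_n\|\le M,\qquad\|u_n\|_\infty=1,\qquad\mathcal N_n\to0 .$$
In particular $f_n\to0$ in $L^2$. After a translation, $|u_n(0)|\ge1/2$.

Pass to a subsequence such that $|B_n|$ converges vaguely to a finite measure $\mu$, and $|u_n|\to u_\infty$ in $L^2_{\rm loc}$. The second convergence is possible by (D.1) and (D.2). By (D.2), $u_\infty\ne0$. We show in four steps that $u_\infty=0$. Whenever a cutoff $\zeta$ is used, the commutator
$$[H_n,\zeta]u_n=-2i\nabla\zeta\cdot\mathbf D_{\mathbf A_n}u_n-(\Delta\zeta)u_n$$
is estimated by (D.2).

**Step 1. No radiation.** We prove that
$$\|u_\infty\|_{L^2(\mathbb D(0,R))}=o(R^{1/2})\qquad\text{as }R\to\infty. \tag{2.15}$$

Let $v_n$ be either wave in (2.9). Fix $x$ and $g\in L^2(\mathbb R)$. Let $\gamma_n$ solve the corresponding homogeneous equation (2.10) with $\gamma_n(x)=g$. By (2.11), $\gamma_n$ is $O(\|g\|_2)$ in $L^6\cap L^\infty_xL^2_y$.

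Choose $x_n\in[x,x+1/\varepsilon_n]$ with $\|v_n(x_n)\|_2\lesssim\mathcal N_n$. Integrating the derivative of $\langle v_n,\gamma_n\rangle_{L^2_y}$ over $[x,x_n]$ gives
$$|\langle v_n(x),g\rangle|\lesssim\mathcal N_n\|g\|_2+\int\|\gamma_n\mathbf 1_{\{x'>x\}}\|_{L^1(\mathbb D(\mathbf z,3))}\,(\omega*|B_n|)(\mathbf z)\,d\mathbf z .$$
The local norm in this integral is $O(\|g\|_2)$ and vanishes when $z_1<x-3$. By Lemma A.1, it tends to zero as $|\mathbf z|\to\infty$, uniformly in $n$. Since $\omega*|B_n|\to\omega*\mu$ vaguely,
$$\limsup_n|\langle v_n(x),g\rangle|\lesssim\|g\|_2\,(\omega*\mu)(\{z_1\ge x-3\}).$$
Integrating to the left gives the same bound with $\{z_1\le x+3\}$.

Let $V_n=\chi(\Pi_2)U_n$. By (2.9), every weak limit of $V_n(x,\cdot)$ has $L^2$ norm at most $\beta(x)$, where $\beta$ is bounded and tends to zero at $\pm\infty$. These functions are bounded in $H^1_y$, uniformly in $x$, by Lemma 2.4 and their frequency support. Hence
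$$\limsup_n\|V_n(x,\cdot)\|_{L^2(-R,R)}\le\beta(x)\qquad\text{for every }R.$$

Consider the seminorm on sequences
$$[g_n]=\limsup_{R\to\infty}\,\limsup_{n\to\infty}R^{-1/2}\|g_n\|_{L^2(\mathbb D(0,R))} .$$
Fatou's lemma gives $[\chi(\Pi_2)U_n]=0$, and by symmetry $[\chi(\Pi_1)U_n]=0$. Convolving the modulus with a fixed finite measure preserves this property, because the uniform bound in $\|\cdot\|_*$ controls the tail of the measure. Also $[W_n]=0$, since $W_n$ is bounded in $L^2$. Thus $[U_n]=0$ by (2.8). Finally $[u_n]<\infty$ by Lemma 2.4, so (2.7) gives $[u_n]=0$. This is (2.15).

**Step 2. Rapid decay.** Fix $K\ge8$, and take $R\ge R_K$ with $\mu(\{r\ge R\})<c_K$. Apply Lemma 2.6 to $\zeta u_n$, where $\zeta$ rises from $0$ to $1$ on $[2R,3R]$ and falls to $0$ on $[R'/2,R']$. Letting $n\to\infty$ gives
$$\|e^\varphi\zeta u_\infty\|_\infty\lesssim_Ke^{\varphi(3R)}R^{-1/2}\|u_\infty\|_{L^2(r<4R)}+e^{\varphi(\infty)}R'^{-1/2}\|u_\infty\|_{L^2(r<2R')} .$$
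Let $R'\to\infty$ and use (2.15). Since $\varphi(4R)-\varphi(3R)\ge KR/8$, we get $u_\infty\lesssim_Ke^{-KR/8}$ on $\{r\ge4R\}$ for all large $R$. As $K$ is arbitrary, $u_\infty$ decays faster than every exponential.

**Step 3. Vanishing on a half-plane.** Take $R$ with $\mu(\{x\ge R\})<c_0$. Apply Lemma 2.5 with $E=1$ to $\zeta_1(x)\zeta_2(\mathbf x/R')u_n$. Here $\zeta_1$ rises from $0$ to $1$ on $[R+1,R+2]$, and $\zeta_2\in C_c^\infty$ equals $1$ near the origin. Let $n\to\infty$ and then $R'\to\infty$. Step 2 removes the outer commutator, and we obtain
$$e^{\tau x}\zeta_1u_\infty\le Ce^{\tau(R+2)}$$
with $C$ independent of $\tau$. So $u_\infty=0$ for $x>R+2$.

**Step 4. Unique continuation.** Let $\Sigma$ be the support of $u_\infty$, and let $Z$ be the finite set of atoms of $\mu$ with mass at least $c_0$. The connected set $\mathbb R^2\setminus Z$ meets both $\Sigma$ and its complement, so it contains a boundary point of $\Sigma$. Choose $z_0\notin\Sigma$ so close to that point that a nearest point $z_1\in\Sigma$ to $z_0$ is not in $Z$.

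Use the conformal coordinate $\xi=(z_1-z_0)/(z-z_0)$. Then $z_1$ becomes $1$, and $\Sigma$ lies in $\{|\xi|\le1\}$. In particular
$$\operatorname{Re}\xi\le1-\tfrac12|\xi-1|^2\qquad\text{on }\Sigma.$$
We transport the potentials as 1-forms, which preserves the total variation of the fields. Near $\xi=1$ the equation becomes $H_nu_n=|dz/d\xi|^2(u_n+f_n)$. For small $s$ and large $n$, the field has total variation less than $c_0$ on $\{|\xi-1|\le3s\}$.

Let $\zeta=1$ on $\{|\xi-1|\le s\}$, with support in $\{|\xi-1|\le2s\}$. Apply Lemma 2.5 with $E=0$ to $\zeta u_n$. For large $\tau$, the term $|dz/d\xi|^2\zeta u_n$ is absorbed by the left side. The compact set
$$\operatorname{supp}\nabla\zeta\cap\{\operatorname{Re}\xi\ge1-s^2/4\}$$
misses $\Sigma$, so the commutator tends to zero in $L^2$ there. Elsewhere it is bounded in $L^2$. Hence
$$e^{\tau\operatorname{Re}\xi}\zeta u_\infty\le Ce^{\tau(1-s^2/4)}$$
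for all large $\tau$. So $u_\infty$ vanishes near $z_1\in\Sigma$, a contradiction. ∎

This completes the proof of Proposition 2.1.

### 2.5. Resolvent and spectrum

*Proof of Theorem 1.1.* Let $f_1=(H+1)^{-1}f$ and $u=(H-z)^{-1}f_1$, so that
$$(H-z)^{-1}f=f_1+(z+1)u .$$
The kernel $\mathcal G$ of $(1-\Delta)^{-1}$ lies in $L^s$ for $1\le s<\infty$, and $\mathcal G^\sharp\in L^1\cap L^\infty$. Since $1<q'\le6/5$, (D.1) and Young's inequality give
$$\|f_1\|_q+\|f_1^\sharp\|_{6/5}\lesssim\|f\|_{q'} .$$
The second norm also controls $\|f_1\|_{6/5}+\|f_1\|_2$.

If $|\operatorname{Im}z|\ge\operatorname{Re}z$, rescale so that $|z|=1$. Then $\|u\|_2+\|Hu\|_2\lesssim\|f_1\|_2$, and (D.2) bounds $\|u\|_q$.

Otherwise rescale so that $z=1\pm i\varepsilon$ with $0<\varepsilon<1$. Taking imaginary parts in the equation gives $\varepsilon\|u\|_2^2\le\|f_1\|_{6/5}\|u\|_6$. Proposition 2.1 with $f_2=\pm i\varepsilon u$ yields
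$$\|u\|_6+\|u\|_\infty\lesssim\|f\|_{q'}+\|f\|_{q'}^{1/2}\|u\|_6^{1/2} .$$
Thus $\|u\|_q\lesssim\|f\|_{q'}$. ∎

*Proof of Corollary 1.2.* Let $B$ be any finite measure and $f\in L^2\cap L^{6/5}$. By Theorem 1.1, $\langle f,(H_B-E-i\varepsilon)^{-1}f\rangle$ is bounded uniformly in $\varepsilon>0$ and locally uniformly in $E>0$. By Stone's formula, the spectral measure of $f$ is absolutely continuous on $(0,\infty)$. Such $f$ are dense. Finally, $H_Bu=0$ implies $\nabla|u|=0$, and hence $u=0$. ∎

## 3. Estimates for time-dependent solutions

We first describe the mechanism and then prove Theorem 1.3.

### 3.1. Formal picture

Superpose the waves $v_\pm$ over the energy $E$. Then (2.10) becomes an evolution in $x$ in the Hilbert space $\mathcal H=L^2(dE\,dy)$. Its free solutions are solutions of the free Schrödinger equation on $\mathbb R\times\mathbb R^2$. Proposition 2.1 and (1.2) make the magnetic terms integrable in $x$ with values in $\mathcal H$. Duhamel's formula in $x$ therefore writes the solution as an integrable superposition of free waves cut off to half-planes. Such cutoffs do not increase Strichartz norms.

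### 3.2. Proof of Theorem 1.3

By (D.4), Minkowski's inequality and scaling, we may assume that $\|u_0\|_2=1$ and that $u_0$ has spectral support in $[0.95,1.05]$.

Let $\zeta(t)=\int e^{-its}\psi(s)\,ds$, where $\psi\in C_c^\infty(-1,1)$ has integral one. By Fatou's lemma, it suffices to bound $u(t)=\zeta(\varepsilon t)e^{-itH}u_0$ in $L^p_tL^q_{\mathbf x}$, uniformly for $0<\varepsilon\le0.05$.

**From $u$ to $U$.** Fix $t$. We have $u\in L^2\cap L^\infty$ by (D.2), and $\|Hu\|_q\lesssim\|u\|_q$ by the multiplier theorem in Appendix D. Let $n_s(\mathbf x)=\|u\|_{L^s(\mathbb D(\mathbf x,1))}$. Then (D.2) gives $\|n_\infty\|_q\lesssim\|u\|_q$, and so
$$\|u\|_q^q\lesssim\int n_1n_\infty^{q-1}\lesssim\|n_1\|_q\|u\|_q^{q-1} .$$
By (2.5) with $E=0$, $\|n_1\|_q\lesssim\|U^\sharp\|_q+\delta\|u\|_q$. Taking $\delta$ small, we obtain
$$\|u(t)\|_q\lesssim\|U(t)^\sharp\|_q. \tag{3.1}$$

**Decomposition in energy.** We have
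$$u(t)=\int_{0.9}^{1.1}e^{-itE}u_E\,dE,\qquad u_E=\varepsilon^{-1}\psi\Big(\frac{E-H}{\varepsilon}\Big)u_0 .$$
Apply Section 2 to $u_E$, with $f_1=0$ and $f_2=f_E=(H-E)u_E$. The spectral theorem gives $\int\mathcal N_E^2\,dE\lesssim1$. Proposition 2.1 and Lemma 2.4 give
$$\|u_E\|_\infty+\|v_{\pm,E}\|_{L^\infty_xL^2_y}+\|W_E\|_2\lesssim\mathcal N_E. \tag{3.2}$$

The maps $u\mapsto U$ and $U\mapsto W$ do not depend on $E$. By Plancherel and Cauchy–Schwarz in $E$, the function $W$ is bounded in $L^2_tL^2_{\mathbf x}\cap L^\infty_tL^2_{\mathbf x}$. Hence $W^\sharp$ is bounded in $L^p_tL^q_{\mathbf x}$. By (2.8), (3.1) and symmetry, it remains to bound $\chi(\Pi_2)U$.

**The travelling part.** Let $g\in\mathcal H$ be supported in $0.9\le E\le1.1$, with $y$-frequencies $|\eta|\le0.9$. Consider
$$\int e^{-itE}\,\frac{e^{\pm ixk_E}}{2k_E}(D_y)\,g_E\,dE .$$
After the change of variable $\xi=\pm k_E(\eta)$, whose Jacobian is bounded above and below, this is a free Schrödinger solution with data of $L^2$ norm $O(\|g\|_{\mathcal H})$. Its $L^p_tL^q_{\mathbf x}$ norm is therefore $O(\|g\|_{\mathcal H})$.

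Now $(D_x\mp k_E(D_y))v_\pm=G_\pm-Tv_\pm$, and both sides have the support just described. Let $I$ be an interval of length $1/\varepsilon$. Choose a starting point in $I$ by averaging $\|v_\pm(x)\|_{\mathcal H}^2$. Duhamel's formula in $x$ and (2.9) give
$$\|\chi(\Pi_2)U\|_{L^p_tL^q(I\times\mathbb R)}\lesssim\sum_\pm\Big(\varepsilon^{1/2}\|v_\pm\|_{L^2(I;\mathcal H)}+\|G_\pm-Tv_\pm\|_{L^1(I;\mathcal H)}\Big). \tag{3.3}$$
By (2.10) and (3.2),
$$\|(G_\pm-Tv_\pm)(x)\|_{\mathcal H}\lesssim\|(\omega*f_E^\sharp)(x)\|_{\mathcal H}+\|(\omega*m)(x)\|_{L^2_y}+\|T(x)\|_{L^\infty_y} .$$
The first term is $O(\varepsilon^{1/2})$ in $L^2_x$, and the other two are $O(1)$ in $L^1_x$. Also $\|v_\pm\|_{L^2_x\mathcal H}\lesssim\varepsilon^{-1/2}$.

So the right sides of (3.3) are $O(1)$ in $\ell^2$ over a partition of $\mathbb R$ into such intervals. Since $p,q\ge2$, summation gives $\|\chi(\Pi_2)U\|_{L^p_tL^q_{\mathbf x}}\lesssim1$. ∎

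## Appendix A. Local decay for the one-dimensional equation

Here we use that (1.1) is a superposition of sign functions.

**Lemma A.1 (Uniform local decay).** *Fix $k=k_1$, $x_0\in\mathbb R$ and $g\in L^2(\mathbb R)$. Let $\gamma$ solve $(D_x+T[\tilde B]\mp k(D_y))\gamma=0$ with $\gamma(x_0)=g$. Then $\gamma^\sharp(\mathbf z)\to0$ as $|\mathbf z|\to\infty$, uniformly for $\|B\|\le M$.*

*Proof.* We treat the upper sign; the other is identical. Define the contractions
$$\Theta(x,y')=e^{-ixk(D_y)}\operatorname{sgn}(y-y')\,e^{ixk(D_y)}=\operatorname{sgn}\big(y-xk'(D_y)-y'\big).$$
Every sequence $\Theta(x_n,y_n')$ has a strongly convergent subsequence. This is clear for bounded parameters. Otherwise divide the argument of the sign by $|x_n|+|y_n'|$. Along a subsequence, the resulting operators converge on the Schwartz space, a common core, to $c_1k'(D_y)+c_2$ with $|c_1|+|c_2|=1$. This limit has trivial kernel, because $k'$ is strictly monotone. The signs therefore converge strongly [RS, Theorems VIII.24 and VIII.25].

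The function $c(x)=e^{-ixk(D_y)}\gamma(x)$ satisfies
$$c'(x)=\frac i2\int\tilde B(x,y')\Theta(x,y')c(x)\,dy' .$$
Let $\mathcal C_j$ be the closed absolutely convex hull of all $j$-fold products of operators $\Theta$ applied to $c(x_0)$. It is compact and lies in the ball of radius $\|g\|_2$. The $j$-th term of the Dyson series for $c(x)$ belongs to $(M^j/j!)\,\mathcal C_j$. So $c(x)$ stays in a compact subset of $L^2$ that is independent of $x$ and $B$.

For $c$ in a compact set, $\|e^{ixk(D_y)}c\|_{L^2(|y-y_0|<3)}\to0$ uniformly as $|(x,y_0)|\to\infty$. For large $|x|$ this follows from dispersive decay and the density of $L^1\cap L^2$. For bounded $x$ it follows from compactness. ∎

## Appendix B. Two lemmas in polar coordinates

For $r\ge1$ and $\nu=|\ell|$, set
$$\lambda=\frac{\nu^2}{r^2}-1,\qquad\kappa=(\lambda^2+r^{-4/3})^{1/4},\qquad d=|r-\nu|+r^{1/3},\qquad s=\min(d,r).$$
Direct calculation gives
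$$\kappa^2\sim\frac dr\Big(1+\frac dr\Big),\qquad|\partial_r^j\kappa|\lesssim\kappa s^{-j}\ \ (j=1,2),\qquad\kappa s\gtrsim1,\qquad|\partial_\nu\log\kappa|\lesssim d^{-1}. \tag{B.1}$$
In particular,
$$\sum_{|\ell|\le2r}\kappa^{-1}\lesssim r,\qquad\kappa\gtrsim1\ \text{ for }|\ell|>2r,\qquad\int_{2^j}^{2^{j+1}}\kappa^{-1}dr\lesssim2^j. \tag{B.2}$$

**Lemma B.1 (One mode).** *Let $K\ge8$, let $R$ be large in terms of $K$ and $M$, and let $\varphi$ be as in (2.14). Suppose that $|\alpha(r)|\le M$ and that $P,Q\in C^1_c(R,\infty)$ satisfy*
$$P'=Q+g_1,\qquad Q'=VP+g_2,\qquad V=\frac{(\ell+\alpha)^2-1/4}{r^2}-1 .$$
*Then, uniformly in $\ell$ and $R$,*
$$\sup_re^\varphi(\kappa^{1/2}|P|+\kappa^{-1/2}|Q|)\lesssim_K\mathcal I:=\int e^\varphi(\kappa^{1/2}|g_1|+\kappa^{-1/2}|g_2|)\,dr .$$

*Proof.* Use the Liouville–Green variables $Y=\kappa^{1/2}P$ and $Z=\kappa^{-1/2}Q-(\kappa^{-1/2})'P$. By (B.1), $|(Y,Z)|\sim\kappa^{1/2}|P|+\kappa^{-1/2}|Q|$. With $\sigma=\operatorname{sgn}\lambda$,
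$$Y'=\kappa Z+h_1,\qquad Z'=(\sigma\kappa+\mathfrak e)Y+h_2,\qquad \mathfrak e=\frac{V-\sigma\kappa^2}\kappa-\kappa^{-1/2}(\kappa^{-1/2})'' .$$
The function $h=e^\varphi(|h_1|+|h_2|)$ satisfies $\int h\lesssim\mathcal I$. Moreover
$$|\mathfrak e|+(\kappa-|\lambda|^{1/2})\lesssim\frac{\nu+1}{r^2\kappa}+\frac{r^{-4/3}}{\kappa^3}+\frac1{\kappa s^2}\lesssim\begin{cases}(\nu+1)r^{-2}+r^{-4/3},&r\ge2\nu,\\(\nu d)^{-1/2}+\nu^{1/6}d^{-3/2},&\nu/2\le r\le2\nu,\\r^{-1},&r\le\nu/2.\end{cases} \tag{B.3}$$
The right side has integral $O(1)$ over $r\ge\max(1,\nu/2)$. If $\nu\le2KR$, it has integral $O(\log K)$ over all of $r\ge R$.

*Low modes, $\nu\le KR$.* The principal part of the system is a rotation where $\sigma=-1$. Where $\sigma=1$, it has growth rate at most $\kappa$, and $\lambda^{1/2}\le\varphi'$. Grönwall's inequality from $+\infty$ and (B.3) give the claim.

*High modes, $\nu>KR$.* Now $\kappa\ge\varphi'$. Let $r_1=\nu-L\nu^{1/3}$, with $L$ large. We take $R$ large enough that $r_1\ge\nu/2$. Since $\int_{r_1}^\nu\kappa\lesssim_L1$ and $\varphi$ is nondecreasing, Grönwall's inequality gives the claim on $[r_1,\infty)$, with a constant depending on $L$.

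On $[R,r_1]$, (B.3) gives $|\mathfrak e|\le\eta\kappa$ with $\eta\lesssim1/L$. We also have
$$|\mathfrak e|\le \mathfrak e_1+\tfrac12(\kappa-\varphi'),\qquad \mathfrak e_1\ge0,\qquad\int \mathfrak e_1\lesssim\log K .$$
Indeed, we may take $\mathfrak e_1=|\mathfrak e|$ unless $\nu>2KR$ and $r<\nu/2$. In that case $\kappa-\varphi'\ge\nu/3r$, and we may take $\mathfrak e_1=0$.

The functions $X_\pm=e^\varphi|Y\pm Z|$ then satisfy, almost everywhere on $[R,r_1]$,
$$X_+'\ge\tfrac\kappa2(X_+-2\eta X_-)-h,$$
$$X_-'\le \mathfrak e_1(X_++X_-)-\tfrac12(\kappa-\varphi')(X_--X_+)+h .$$
Integrating the first inequality from $r_1$ gives
$$\max X_+\le X_+(r_1)+2\eta\max X_-+\textstyle\int h .$$
Apply Grönwall's inequality to $(X_--\max X_+)_+$, starting from $X_-(R)=0$. This gives
$$\max X_-\le C_K\big(\max X_++\textstyle\int h\big),$$
with $C_K$ independent of $L$. Choose $L$ so that $4\eta C_K\le1$. ∎

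**Lemma B.2 (Angular multipliers).** *Let $r\ge1$. Suppose that $a(\theta)$ has mean zero and $\|\partial_\theta^ja\|_{L^1}\le r^{j-1}b$ for $j=1,2$. Then $\kappa^{\pm1/2}a\kappa^{\mp1/2}$ has norm $O(b)$ on $L^2(d\theta)$, where $\kappa$ acts as a Fourier multiplier.*

*Proof.* We have $\|a\|_\infty\le b$ and $|\hat a(n)|\lesssim b|n|^{-1}(1+|n|/r)^{-1}$. The operator $\kappa^{\pm1/2}a\kappa^{\mp1/2}-a$ has entries
$$\hat a(\ell-\ell')\big((\kappa_\ell/\kappa_{\ell'})^{\pm1/2}-1\big).$$
Let $d_>$ and $d_<$ be the larger and the smaller of $d_\ell,d_{\ell'}$. If $|\ell-\ell'|\le d_>/2$, the last bound in (B.1) shows that the entry is $O(b/d_>)$. Otherwise the first bound in (B.1) shows that it is $O(b\,d_>^{-3/4}d_<^{-1/4})$. The latter bound thus holds in both cases. Each unit interval contains $d_\ell$ for boundedly many $\ell$, so Schur's test with the weights $d_\ell^{-1/2}$ applies. ∎

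## Appendix C. Fields that are measures

**Lemma C.1 (Approximation).** *Let $B$ be a finite measure. The form on $\mathcal Q_B$ is closed and densely defined. If $B_n=\rho_{1/n}*(\mathbf 1_{|\mathbf x|<n}B)$, then $H_{B_n}\to H_B$ in the strong resolvent sense.*

Since $\|B_n\|\le\|B\|$, and since the resolvents and unitary groups converge strongly, Theorems 1.1 and 1.3 pass from $B_n$ to $B$ by Fatou's lemma.

*Proof.* We have $\mathbf A_n\to\mathbf A$ in $L^{3/2}_{\rm loc}$. Every $u\in\mathcal Q_B$ lies in $W^{1,1}_{\rm loc}$ and satisfies $|\nabla|u||\le|\mathbf D_{\mathbf A}u|$. Thus the form norm controls $\|u\|_3$, and the form is closed. For the same reason, if $u_n\rightharpoonup u$ in $L^2$ and $\mathbf D_{\mathbf A_n}u_n$ is bounded in $L^2$, then $u\in\mathcal Q_B$ and $\mathbf D_{\mathbf A_n}u_n\rightharpoonup\mathbf D_{\mathbf A}u$.

By Mosco's criterion [Mos], it remains to prove density and to find, for each $u$ in a form core, a sequence $u_n\to u$ with $\mathbf D_{\mathbf A_n}u_n\to\mathbf D_{\mathbf A}u$ in $L^2$.

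Let $\sigma$ be a finite positive measure and $\Phi=\Gamma(n\,\cdot)*\sigma$. For $\lambda>0$ and $0\le\psi\in C_c^\infty$,
$$\lambda^2\int\psi|\nabla\Phi|^2e^{-\lambda\Phi}\le\int\Delta\psi\,(e^{-\lambda\Phi}-1)+\lambda\int\psi\,(\rho_{1/n}*\sigma)-\lambda\int\psi e^{-\lambda\Phi}d\sigma. \tag{C.1}$$
For smooth $\sigma$ this follows by integration by parts, as in Lemma 2.2. In general, apply it to $\rho_h*\sigma$ and let $h\to0$. Use Fatou's lemma on the left. For the last term use Jensen's inequality and the uniform bound $\rho_h*\rho_h*\Phi\le\Phi+o(1)$, which holds because $\Delta\Phi$ is bounded above.

Let $\Phi_n^\pm=\Gamma(n\,\cdot)*B_\pm$ and $\Psi=\Gamma*|B|$. Then
$$\mathbf A-\rho_{1/n}*\mathbf A=-\nabla^\perp(\Phi_n^+-\Phi_n^-),$$
and $\mathbf A_n-\rho_{1/n}*\mathbf A\to0$ locally uniformly. By (C.1) with $n=1$, we have $e^{-\lambda\Psi}C_c^\infty\subset\mathcal Q_B$ for every $\lambda>0$. This proves density.

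The same inequality gives $\nabla e^{-\lambda\Psi}\to0$ in $L^2_{\rm loc}$ as $\lambda\to0$. Truncating, cutting off and multiplying by $e^{-\lambda\Psi}$, we obtain a form core of compactly supported functions that satisfy $|u|\le Ce^{-\lambda\Psi}$ for some $C,\lambda>0$.

Take such a $u$. Wherever $\Psi<\infty$, we have $\Phi_n^\pm\to0$. Hence (C.1) gives, for every $\psi\in C_c^\infty$ with $\psi\ge|u|^2$,
$$\limsup_n\int|u|^2|\nabla\Phi_n^\pm|^2e^{-2\Phi_n^\pm}\le\int_{\{\Psi=\infty\}}\psi\,d|B| .$$
The function $e^{-2\lambda\Psi}$ is upper semicontinuous and vanishes on $\{\Psi=\infty\}$. So $\psi$ can be chosen to make the right side arbitrarily small. It follows that $u_n=e^{-\Phi_n^+-\Phi_n^-}u$ is the required sequence. ∎

## Appendix D. Standard estimates

Let $\mathbf A$ be smooth. None of the constants below depends on $\mathbf A$.

**Kato's and the diamagnetic inequalities** [AHS]. We have
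$$|\nabla|u||\le|\mathbf D_{\mathbf A}u|,\quad-\Delta|u|\le|Hu|,\quad|e^{-tH}g|\le e^{t\Delta}|g|,\quad|(H+1)^{-1}g|\le(1-\Delta)^{-1}|g|. \tag{D.1}$$

**Local bounds.** Let $(H-E)u=f$ with $0\le E\le2$, and let $\mathbb D_r\subset\mathbb D_{r'}$ be concentric discs with $r<r'$. Then
$$\|u\|_{L^\infty(\mathbb D_r)}+\|\mathbf D_{\mathbf A}u\|_{L^2(\mathbb D_r)}\lesssim_{r,r'}\|u\|_{L^1(\mathbb D_{r'})}+\|f\|_{L^2(\mathbb D_{r'})}. \tag{D.2}$$
The first term is controlled by the subsolution estimate [HL, Theorem 4.1] applied to $|u|$. The second is controlled by testing the equation against a cutoff of $u$.

**Strichartz estimates** [KeT]. Suppose that a unitary group has $L^1\to L^\infty$ norm $O(|t|^{-n/2})$, with $n=1$ or $2$. Then it satisfies the homogeneous and inhomogeneous $L^p_tL^q$ estimates for $2/p+n/q=n/2$ and $2\le q<\infty$. This applies to $e^{it\Delta}$ with $n=2$. By van der Corput's lemma it also applies to $e^{\pm ixk(D_y)}$ with $n=1$. In particular, on any interval containing $x_0$,
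$$\|v\|_{L^6\cap L^\infty_xL^2_y}\lesssim\|v(x_0)\|_2+\|(D_x\mp k(D_y))v\|_{L^{6/5}+L^1_xL^2_y}. \tag{D.3}$$

**Spectral multipliers** [DOS]. By the Gaussian bound in (D.1), $F(H)$ is bounded on $L^q$ for $1<q<\infty$ whenever $|F^{(j)}(s)|\lesssim s^{-j}$ for $0\le j\le2$. Choose $\psi\in C_c^\infty(0.95,1.05)$ and $a>1$ with $\sum_{j\in\mathbb Z}\psi(a^{-j}s)^2=1$ for $s>0$. Since $\ker H=\{0\}$, Khintchine's inequality and duality give
$$\|g\|_q\lesssim\Big\|\Big(\sum_j|\psi(a^{-j}H)g|^2\Big)^{1/2}\Big\|_q. \tag{D.4}$$
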